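\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbf{C}}
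\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\into}{\hookrightarrow}
\newcommand{\abs}{|\cdot|}

\title{The local Gan--Gross--Prasad conjecture for general spin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local Gan--Gross--Prasad conjecture for general spin groups over $p$-adic fields, in every dimension and codimension, for all generic parameters and all central characters. Outside low rank, it was known only when the central character is a square, where it reduces to the case of special orthogonal groups. The same argument establishes the endoscopic parametrisation of $L$-packets which the conjecture presupposes. As an application, we remove a hypothesis from a theorem of Loeffler and Zerbes on the Euler system for $\GSp_4$.
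\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

In \cite{LZ24}, Loeffler and Zerbes determine how the Euler system for $\GSp_4$ depends on its test data, using branching laws for the subgroup $\GL_2\times_{\GL_1}\GL_2$ of $\GSp_4$. This is the pair $\GSpin_4\subset\GSpin_5$. If the central character is a square, one can twist it away and apply the local Gan--Gross--Prasad conjecture for special orthogonal groups \cite{GP92,GGP12}, which was proved by Waldspurger and M\oe glin--Waldspurger \cite{Wal12b,MW12}. For other central characters there has been no such theorem, and this is why Theorem B of \cite{LZ24} carries an extra hypothesis.

In this paper we prove the conjecture for all general spin groups over $p$-adic fields. A character $\omega$ of $F^\times$ is a square exactly when $\omega(-1)=1$, so the new case is that of representations which are genuine on the spin group.

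\subsubsection*{Earlier work}
The multiplicities in question are at most one, by Emory--Takeda \cite{ET23} in codimension one and Yan \cite{Yan25} in general. The global conjecture was formulated by Emory \cite{Emo20}. The root number criterion for arbitrary central characters has been treated in low rank, by means of exceptional isomorphisms: see \cite{Tun83,Sai93} for dimensions $(3,2)$, \cite{Pra90,Pra07} for $(4,3)$, and \cite{PTB11} for $(5,2)$. There are partial results for $(5,4)$ in \cite{Pra96}.

\subsection{Main results}

Let $F$ be a finite extension of $\mathbf{Q}_p$, for any prime $p$. Let $V$ and $W$ be quadratic spaces over $F$, of odd and even dimension respectively. The pair is \emph{relevant} if the smaller space embeds in the larger one with split orthogonal complement. Let $\pi$ and $\sigma$ be representations of $\GSpin(V)$ and $\GSpin(W)$ on which the central subgroup $F^\times$ acts by $\omega$ and $\omega^{-1}$. We write $m(\pi,\sigma)$ for the dimension of the space of Bessel functionals on $\pi\otimes\sigma$. If $W$ is a hyperplane in $V$, this space is $\Hom_{\GSpin(W)}(\pi\otimes\sigma,\CC)$.

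A \emph{parameter} for $V$ is a representation $\phi$ of $W_F\times\SL_2(\CC)$ of dimension $\dim V-1$ admitting a non-degenerate alternating form with values in $\omega$. A parameter for $W$ is a representation $\phi'$ of dimension $\dim W$ admitting a non-degenerate symmetric form with values in $\omega^{-1}$, such that $\omega^{\dim W/2}\det\phi'$ is the discriminant character of $W$. A parameter is \emph{generic} if its adjoint $L$-function is holomorphic at $s=1$. Let $A_\phi$ and $A_{\phi'}$ be the component groups of the centralisers in $\Sp(\phi)$ and $\SO(\phi')$. Put
\[ E(\phi,\phi')=\varepsilon(\tfrac12,\phi\otimes\phi')\cdot(\det\phi')(-1)^{\dim\phi/2}\in\{\pm1\}. \]
Writing $\phi^s$ for the $(-1)$-eigenspace of an involution $s$ centralising $\phi$, we obtain characters
\[ \chi(s)=E(\phi^s,\phi')\ \text{ of }A_\phi,\qquad \chi'(s')=E(\phi,\phi'^{s'})\ \text{ of }A_{\phi'}. \]
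The Vogan $L$-packet of $\phi$ consists of representations $\pi_{\phi,\eta}$ of the pure inner forms, indexed by the characters $\eta$ of $A_\phi$, and likewise for $\phi'$. In even dimension they are taken up to the outer automorphism, which does not affect $m(\pi,\sigma)$.

\begin{introtheorem}\label{thmA}
Let $\phi$ and $\phi'$ be generic parameters. Then $\pi_{\phi,\chi}$ and $\pi_{\phi',\chi'}$ live on a relevant pair of spaces. For any members of the two packets living on a relevant pair, we have
\[ m(\pi_{\phi,\eta},\pi_{\phi',\eta'})=\begin{cases}1&\text{if $(\eta,\eta')=(\chi,\chi')$,}\\0&\text{otherwise,}\end{cases} \]
and the higher homology of the Bessel subgroup vanishes. The same holds for arbitrary parameters if the representations are replaced by their standard modules.
\end{introtheorem}

The existence of these packets is itself part of what we prove. M\oe glin \cite{Moe14} classified the stable packets of discrete series of quasi-split general spin groups by twisted endoscopy, but did not compute the coefficients in the character identities. See \cite{AMS22} and \cite[\S1.1]{EH26} for the status of the correspondence. Starting from M\oe glin's stable characters, the expected identities force a formula for the character of $\pi_{\phi,\eta}$ when $\phi$ is tempered. This formula defines a virtual character $X_{\phi,\eta}$, \emph{a priori} with complex coefficients; see \eqref{eq:X}.

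\begin{introtheorem}\label{thmB}
Each $X_{\phi,\eta}$ is the character of an irreducible tempered representation $\pi_{\phi,\eta}$, averaged over the outer automorphism. Up to that automorphism, every irreducible tempered representation arises from exactly one pair $(\phi,\eta)$. Thus the tempered $L$-packets of general spin groups and their pure inner forms satisfy the twisted and the ordinary endoscopic character identities.
\end{introtheorem}

The remaining packets are defined by the Langlands classification. Finally, a simple special case gives the statement expected in \cite{LZ24}.

\begin{introtheorem}\label{thmC}
Corollary 2.3.5 and Theorem B of \cite{LZ24} hold for all central characters. In particular, the $\GSp_4$ Euler system classes attached to $\Pi$ vanish if $\Pi$ is non-generic at some finite prime.
\end{introtheorem}

\subsubsection*{The method}
Waldspurger's proof does not carry over as it stands. His formula for root numbers \cite{Wal12a} concerns general linear groups whose ranks have opposite parity, and if $\omega(-1)=-1$ there is no representation $\tau\cong\tau^\vee\otimes\omega$ of odd dimension. Instead we deduce the general case from the case $\omega=1$.

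Let $t(g)$ be the scalar part of $g\in\GSpin$ in the Clifford algebra. Where $t\neq0$, division by $\omega(t)$ turns characters of $\GSpin$ into class functions on $\SO$, and this commutes with endoscopic transfer. In odd dimension, genuine characters vanish on the elliptic elements near $t=0$, so this locus only contributes induced characters (\S\ref{sect:trace}). We then show that the Euler--Poincar\'e characteristic of the branching problem, and the root number, depend only locally on characters (\S\ref{sect:local}). This proves the conjectured formula for Euler--Poincar\'e characteristics of the $X_{\phi,\eta}$. Since Euler--Poincar\'e characteristics of actual representations are integers, the formula forces the discrete $X_{\phi,\eta}$ to be irreducible (\S\ref{sect:packets}). It remains to show that the higher homology vanishes (\S\ref{sect:proofs}).

The Euler--Poincar\'e point of view is due to Prasad \cite{Pra18}, and the last step adapts an argument of R.~Chen \cite{Che23}. The main external inputs are stated in \S\ref{sect:endo}. They include Arthur's classification for special orthogonal groups \cite{Art13}, whose outstanding ingredients are supplied in \cite{AGIKMS,HD26}.

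\subsection{Notation and conventions}

\begin{itemize}
\item We write $\cO$ for the integers of $F$ and $\varpi$ for a uniformiser, and fix an additive character $\psi$ of conductor $\cO$. Representations are smooth, induction and Jacquet functors are normalised, and virtual representations are identified with their characters.

\item The letter $U$ denotes a quadratic space of either parity, and $G(U)=\GSpin(U)(F)$. It is an extension of $\SO(U)$ by $Z=F^\times$, with projection $g\mapsto\bar g$ and spinor norm $\nu$. We call $g$ \emph{compact} if $\bar g$ lies in a compact subgroup. Twisting by a power of $|\nu|$, we assume that $\omega$ is unitary. When a single space is under discussion, $\omega$ denotes its central character.

\item After rescaling, every odd-dimensional space has discriminant $1$. Put $\mu(V)=1$ if $V$ is split and $\mu(V)=-1$ otherwise. Put $\mu(W)=\mu(W\perp L)$, where $L$ is the line making the discriminant $1$. Then $(V,W)$ is relevant if and only if $\mu(V)=\mu(W)$. For a given dimension and discriminant there are at most two spaces $U^\pm$, with $\mu(U^\pm)=\pm1$. The space $U^+$ is quasi-split. In even dimension it contains the split odd space as a hyperplane, and this determines a Whittaker datum as in \cite[\S\S12,\,17]{GGP12}.

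\item Let $c$ be conjugation by an anisotropic vector; it is inner in odd dimension. Put $[\pi]=\frac12(\pi+\pi^c)$. Let $R_\omega(U)$ be the complex span of the $[\pi]$ with $\pi$ irreducible, tempered and $\pi|_Z=\omega$, and let $R_\omega=R_\omega(U^+)\oplus R_\omega(U^-)$. An element is \emph{effective} if it is a sum of classes $[\pi]$. Discrete series are square-integrable modulo $Z$.

\item The stabiliser of an isotropic subspace has Levi subgroup $\GL_k\times G(U_0)$, where $\GL_k$ is embedded so that $\nu$ restricts to $\det$. We write $\tau\rtimes\pi$ for the induced representation, averaged over $c$ when we work in $R_\omega$, and put $\tau^*=\tau^\vee\otimes\omega$. A \emph{$\GL$-component} of $\sigma$ is an irreducible $\tau$ such that some $\tau\otimes\sigma_0$ occurs in a Jacquet module of $\sigma$ of this kind, with $k\geq1$. The \emph{slope} of $\tau$ is the real number $x$ such that $\tau\abs^{-x}$ has unitary central character.

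\item For $\rho$ unitary supercuspidal, $\Delta_\rho[x,y]$ is the essentially square-integrable subrepresentation of $\rho\abs^x\times\rho\abs^{x-1}\times\dots\times\rho\abs^y$. We write $\Jac_{\rho,x}\sigma$ for the sum of the $\sigma_0$ such that $\rho\abs^x\otimes\sigma_0$ occurs in the Jacquet module of $\sigma$. We identify representations of $\GL_k$ with their parameters, and $S_a$ is the $a$-dimensional irreducible representation of $\SL_2(\CC)$.

\item An irreducible representation of $W_F\times\SL_2(\CC)$ is \emph{good} if it has a form of the sign and similitude character under consideration. A parameter is \emph{discrete} if it is a sum of distinct good representations. If $\omega(-1)=-1$, every $\tau\cong\tau^*$ has even dimension, so $A_\phi$ has a $\ZZ/2$-basis indexed by the distinct good summands of $\phi$.

\item A \emph{virtual parameter} is a complex linear combination of tempered parameters for one space. We extend $E$ bilinearly to these. On actual parameters $E$ is multiplicative for direct sums, and it equals $1$ if either argument has the form $\tau\oplus\tau^*$.
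\end{itemize}

\section{Bessel periods and parabolic induction}\label{sect:bessel}

In this section we show that, under a mild condition, the branching problem is unchanged by parabolic induction.

\subsection{Homology of the Bessel subgroup}

Let $U'\subset U$ be a relevant pair, with Bessel subgroup $\SO(U')\ltimes N$ and character $\psi_N$ as in \cite[\S12]{GGP12}. For finite-length representations $\pi$ of $G(U)$ and $\sigma$ of $G(U')$ on which $Z$ acts by mutually inverse characters, we put
\[ B_i(\pi,\sigma)=B_i(\sigma,\pi)=H_i\big(\SO(U')\ltimes N,\ \pi\otimes\sigma\otimes\psi_N^{-1}\big). \]
Thus $m(\pi,\sigma)=\dim B_0(\pi,\sigma)$. These spaces vanish for large $i$, and are unchanged if $c$ is applied to either representation. We shall see in \S\ref{ss:EP} that they are finite-dimensional. We write $\EP(\pi,\sigma)=\sum(-1)^i\dim B_i(\pi,\sigma)$, and set $\EP=0$ on pairs that are not relevant.

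Let $\tau$ be a finite-length representation of $\GL_k$, with Bernstein--Zelevinsky derivatives $\tau^{(j)}$. We say that $\tau$ is \emph{transverse} to $\sigma$ if no irreducible subquotient of $\tau^{(j)}\abs^{1/2}$, for $0\leq j<k$, has the same cuspidal support as the contragredient of a $\GL$-component of $\sigma$.

\begin{proposition}\label{prop:mackey}
If $\tau$ is transverse to $\sigma$, then $B_i(\tau\rtimes\pi,\sigma)\cong\tau^{(k)}\otimes B_i(\pi,\sigma)$ for all $i$.
\end{proposition}

\begin{proof}
Let $U$, $U_0$, $U'$ be the spaces carrying $\tau\rtimes\pi$, $\pi$, $\sigma$.

(i) Suppose $\dim U=\dim U'+1$. The isotropic subspaces not contained in $U'$ form an open $G(U')$-orbit in the flag variety, whose stabiliser acts on $\tau$ through the mirabolic subgroup. The complement consists of at most two closed orbits. The Bernstein--Zelevinsky filtration therefore gives a filtration of $(\tau\rtimes\pi)|_{G(U')}$ with graded pieces
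\[ \tau^{(k)}\otimes\ind_{G(U_0)N}^{G(U')}(\pi\otimes\psi_N^{-1})\qquad\text{and}\qquad \tau^{(j)}\abs^{1/2}\rtimes Y_j\quad(0\leq j<k), \]
for certain smooth representations $Y_j$. This is the computation of \cite[\S15]{GGP12} and \cite[\S3.4]{Che23}. It involves only orbits, unipotent subgroups and modulus characters, which are the same for $G(U)$ as for $\SO(U)$.

By Frobenius reciprocity, the contribution of a piece of the second kind is the homology of a Levi subgroup with coefficients in the tensor product of $\tau^{(j)}\abs^{1/2}\otimes Y_j$ and a Jacquet module of $\sigma$. Transversality and the action of the Bernstein centre of $\GL_{k-j}$ show that this is zero. Shapiro's lemma for the first piece gives the result.

(ii) Suppose $\dim U<\dim U'$. Let $\xi$ be a product of characters in general position, chosen so that $\xi\times\tau\rtimes\pi$ lives in dimension $\dim U'+1$. Both $\xi$ and $\xi\times\tau$ are transverse to $\sigma$, and we apply (i) to each.

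(iii) Suppose $\dim U>\dim U'+1$. By (ii) we may replace $\sigma$ on the left-hand side by $\xi\rtimes\sigma$, in dimension $\dim U-1$. Then (i) gives $B_i(\tau\rtimes\pi,\sigma)\cong\tau^{(k)}\otimes B_i(\pi,\xi\rtimes\sigma)$. If $k=1$, we can remove $\xi$ by (i). Hence the proposition holds whenever $k=1$, and for general $k$ this lets us remove $\xi$ one character at a time.
\end{proof}

\begin{corollary}\label{cor:standard}
Let $\pi=\tau_1\abs^{x_1}\times\dots\times\tau_r\abs^{x_r}\rtimes\pi_0$, where $x_1\geq\dots\geq x_r\geq0$ and $\pi_0$ and the $\tau_j$ are irreducible and tempered. Let $\sigma$ be induced from $\sigma_0$ in the same way. Then $B_i(\pi,\sigma)\cong B_i(\pi_0,\sigma_0)$.
\end{corollary}

\begin{proof}
By symmetry we may assume that $x_1$ is the largest exponent on either side. The subquotients of $(\tau_1\abs^{x_1})^{(j)}\abs^{1/2}$ have slope at least $x_1+\frac12$. By the geometric lemma and Casselman's criterion, the $\GL$-components of $\sigma$ have slope at least $-x_1$. So $\tau_1\abs^{x_1}$ is transverse to $\sigma$. It is generic, so we can remove it and conclude by induction.
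\end{proof}

For special orthogonal groups and $i=0$, this is \cite[Proposition 1.3]{MW12}.

\section{Endoscopic characters}\label{sect:endo}

Here we state the known results from endoscopy that we shall use, and define the $X_{\phi,\eta}$.

\subsection{Stable characters}

Let $J\in\GL_{2n}$ be antidiagonal with alternating entries $\pm1$. Let $\theta$ be the pinned involution
\[ \theta(g,z)=(J\,{}^tg^{-1}J^{-1},\ z\det g) \]
of $\GL_{2n}\times\GL_1$. The groups $G(U^+)$, for $\dim U=2n$ or $2n+1$, are twisted endoscopic groups for $\theta$. Dividing by the central $\GL_1$ gives the usual endoscopic data $\SO(U^+)$ for twisted $\GL_{2n}$. The Whittaker-normalised transfer factors \cite{KS99} are inflated from these quotients.

A tempered parameter $\phi$ gives a $\theta$-stable representation $\Pi_\phi\boxtimes\omega$ of $\GL_{2n}\times\GL_1$. We let $\theta$ act on it so as to fix the Whittaker functional, and write $\widetilde\Theta_\phi$ for the twisted character. We use the word \emph{elliptic} for virtual tempered characters in the sense of \cite{Art93}.

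\begin{theorem}[M\oe glin \cite{Moe14}]\label{thm:moeglin}
For each tempered parameter $\phi$ there is a unique stable element $\Theta_\phi\in R_\omega(U^+)$ whose twisted transfer is $\widetilde\Theta_\phi$. The $\Theta_\phi$ with $\phi$ discrete form a basis of the stable elliptic elements of $R_\omega(U^+)$, and $\Theta_{\tau\oplus\phi\oplus\tau^*}=\tau\rtimes\Theta_\phi$.
\end{theorem}

The discrete case is the main result of \emph{op.cit.}, and the rest follows because transfer commutes with induction. The extension of elliptic character identities that is admitted there is proved in \cite[Ch.~XI]{MW16}. Nothing is asserted about the coefficients of $\Theta_\phi$.

\subsection{Endoscopic transfer}

The elliptic endoscopic groups of $G(U)$ are the groups $(G(U_1^+)\times G(U_2^+))/Z$ lying over those of $\SO(U)$. Again the transfer factors are inflated \cite[\S4.4]{LS87}. Let $T_U(\phi_1,\phi_2)\in R_\omega(U)$ be the transfer of $\Theta_{\phi_1}\otimes\Theta_{\phi_2}$, multiplied by the Kottwitz sign. Here we use the Whittaker-normalised factors for the pure inner form $\SO(U)$ of $\SO(U^+)$. Put $T=T_{U^+}+T_{U^-}\in R_\omega$. The formal properties of transfer factors give
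\begin{equation}\label{eq:Tind}
T_{U^+}(\phi,0)=\Theta_\phi,\qquad T_U(\phi_2,\phi_1)=\mu(U)T_U(\phi_1,\phi_2),\qquad T(\tau\oplus\phi_1\oplus\tau^*,\phi_2)=\tau\rtimes T(\phi_1,\phi_2).
\end{equation}
(The last formula also defines $T$ when one factor is a split plane.) Hence, if an involution $s$ centralising $\phi$ has $(+1)$-eigenspace $\phi_1$ and $(-1)$-eigenspace $\phi_2$, the element $T_{\phi,s}=T(\phi_1,\phi_2)$ depends only on the class of $s$ in $A_\phi$. We define
\begin{equation}\label{eq:X}
X_{\phi,\eta}=\frac1{|A_\phi|}\sum_{s\in A_\phi}\eta(s)\,T_{\phi,s},
\end{equation}
and let $R_\phi\subset R_\omega$ be the span of these elements. Note that $X_{\phi,\eta}$ lives on the space with $\mu(U)=\eta(-1)$.

Suppose now that $\omega(-1)=-1$. In positive even dimension, the product of the vectors of an orthogonal basis is central in $G(U)$, and $c$ multiplies it by $-1$. So $\pi\not\cong\pi^c$ for every irreducible $\pi$. We give $R_\omega$ the elliptic inner product, multiplied by $2$ in positive even dimension. The classes of discrete series are then orthonormal, and orthogonal to all other tempered classes.

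\begin{proposition}\label{prop:endo}
Suppose $\omega(-1)=-1$.
\begin{enumerate}[(a)]
\item The $T(\phi_1,\phi_2)$ with $\phi_1,\phi_2$ discrete are an orthogonal basis of the elliptic part of $R_\omega$. The spaces $R_\phi$ span $R_\omega$. The $X_{\phi,\eta}$ with $\phi$ discrete are orthonormal.
\item Let $x>0$. Then $\Jac_{\rho,x}R_\phi=0$ unless $\phi$ contains $\rho\otimes S_{2x+1}$.
\item Suppose that $\rho\otimes S_{2x+1}$ is good and occurs exactly once in $\phi$, and let $\phi^-$ be obtained by replacing it with $\rho\otimes S_{2x-1}$. Then $\Jac_{\rho,x}R_\phi\subset R_{\phi^-}$. If $x\geq1$ and $\phi=\phi_1\oplus\phi_2$, with this summand in $\phi_1$, then
\[ \Jac_{\rho,x}\Theta_{\phi_1}=\pm\Theta_{\phi_1^-},\qquad \Jac_{\rho,x}T(\phi_1,\phi_2)=\pm T(\phi_1^-,\phi_2), \]
with the same sign in both formulae.
\end{enumerate}
\end{proposition}

\begin{proof}
Transfer identifies the elliptic space, twisted or not, with the orthogonal sum of the stable elliptic spaces of the elliptic endoscopic data, taken invariant under automorphisms. On each summand it multiplies inner products by a constant \cite[Proposition 3.5, Theorem 6.2]{Art96}, \cite[I.4.17]{MW16}. These constants do not depend on $\omega$. By the twisted orthogonality relations \cite[7.3]{MW18}, the $\widetilde\Theta_\phi$ for discrete $\phi$ are orthogonal. If $\phi$ has $k$ summands, the square of the norm of $\widetilde\Theta_\phi$ is $2^k$ times a constant independent of $\omega$. Hence $\langle T_{\phi,s},T_{\phi,s}\rangle/2^k$ depends only on the endoscopic datum. Taking $\omega=1$ and a parameter whose summands all have even dimension, the character identities of Theorem \ref{thm:classical} show that it equals $1$. With \eqref{eq:Tind}, this gives (a).

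Jacquet functors commute with both transfers \cite{Hir04}, \cite[\S2.6]{Moe14}, \cite[Appendix C]{Xu17}. Since $\rho$ is supercuspidal, $\Jac_{\rho,x}T(\phi_1,\phi_2)$ is the sum of two terms, obtained by applying $\Jac_{\rho,x}$ to one factor. On the twisted side, one takes the part $\rho\abs^x\otimes\Pi\otimes(\rho\abs^x)^*$ of the Jacquet module of $\Pi_{\phi_i}$. Here $\Pi=0$ if $\phi_i$ does not contain $\rho\otimes S_{2x+1}$. In case (c) we have $\Pi=\Pi_{\phi_1^-}$, on which the action of $\theta$ is unique up to sign. This gives (b) and (c).
\end{proof}

\subsection{Special orthogonal groups}

\begin{theorem}\label{thm:classical}
Theorems \ref{thmA} and \ref{thmB} hold for $\omega=1$. In particular, if $\omega=1$, then for every relevant pair and all tempered parameters
\begin{equation}\label{eq:star}
\EP\big(T_V(\phi_1,\phi_2),T_W(\phi_1',\phi_2')\big)=\tfrac12\Big(E(\phi_1,\phi_2')E(\phi_2,\phi_1')+\mu(V)\,E(\phi_1,\phi_1')E(\phi_2,\phi_2')\Big).
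\end{equation}
\end{theorem}

\begin{proof}
The character identities are in \cite{Art13,MR18}, and the multiplicities in \cite{Wal12b,MW12}. The higher homology vanishes for tempered representations in codimension one by \cite[Theorem 1.1]{Che23}, which is stated for full orthogonal groups and passes to their subgroups of index two. Corollary \ref{cor:standard} extends this to the other cases. So the left side of \eqref{eq:star} is $E(\phi_2,\phi')E(\phi,\phi_2')$ if $E(\phi,\phi')=\mu(V)$, and zero otherwise. Since $E$ is multiplicative, this equals the right side.
\end{proof}

Twisting by a character of $\nu$ gives Theorems \ref{thmA} and \ref{thmB} whenever $\omega$ is a square. Our first goal is to prove \eqref{eq:star} when $\omega(-1)=-1$.

\section{The Clifford trace}\label{sect:trace}

We now compare characters of $G(U)$ with characters of $\SO(U)$.

\subsection{Compatibility with transfer}

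For $g\in G(U)$, let $t(g)\in F$ be the coefficient of $1$ when $g$ is expanded in the monomials of an orthogonal basis. Up to a constant this is the trace of $g$ on the Clifford algebra, so it is invariant under stable conjugacy and under $c$. It is compatible with inclusions of quadratic spaces, and $t(zg)=z\,t(g)$ for $z\in Z$. If $v,v'$ are isotropic with $vv'+v'v=1$, then $avv'+v'v$ has scalar part $(1+a)/2$. So on a maximal torus, over $\overline F$, we have
\begin{equation}\label{eq:t}
t=a_0\prod_{i=1}^n\frac{1+a_i}2,\qquad a_0^2\,a_1\cdots a_n=\nu,
\end{equation}
where the $a_i^{\pm1}$ are the non-trivial weights on $U$, and the character $a_0$ is determined by the second equation. Put
\[ D(g)=\big|t(g)^2/\nu(g)\big|=\big|\det\tfrac12(1+\bar g)\big|. \]
For compact $g$ we have $D(g)\leq|2|^{-\dim U}$.

For an element $y=(g,z)\theta$ of the twisted space, we put
\[ t(y)=z\,\Pf\big(\tfrac12(gJ+J\,{}^tg)\big)/\Pf(J),\qquad \nu(y)=z^2\det g,\qquad D(y)=|t(y)^2/\nu(y)|. \]
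Conjugation by $h\in\GL_{2n}$ replaces $(gJ,z)$ by $(hgJ\,{}^th,\ z/\det h)$, so these are class functions.

\begin{lemma}\label{lem:t}
If $(g_1,g_2)$ is an endoscopic norm of $g$, then $t(g)=t(g_1)t(g_2)$ and $D(g)=D(g_1)D(g_2)$. If $g$ is a twisted norm of $y$, then $t(y)=t(g)$ and $D(y)=D(g)$.
\end{lemma}

\begin{proof}
The isomorphisms of tori that define norms respect $\nu$, because $\nu$ is dual to the inclusion of the scalar matrices in the dual group. They also respect the set of weights $a_i^{\pm1}$. So the first claim follows from \eqref{eq:t}. For $y=(\operatorname{diag}(b_1,\dots,b_{2n}),z)\theta$, the weights of the norm are $a_i=b_i/b_{2n+1-i}$, whence $a_0=z\,b_{n+1}\cdots b_{2n}$. Then \eqref{eq:t} becomes $z\prod_{i\leq n}\frac12(b_i+b_{2n+1-i})$, which is $t(y)$.
\end{proof}

\begin{definition}
Let $\Theta\in R_\omega(U)$, $\Theta^0\in R_1(U)$ and $0<r\leq1$. We write $\Theta\sim_r\Theta^0$ if
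\[ \Theta(g)=\omega(t(g))\,\Theta^0(g) \]
for all compact regular $g$ with $D(g)\geq r$. We write $\Theta\approx_r\Theta^0$ if, in addition, both characters vanish at the compact regular $g$ with $D(g)<r$. For virtual parameters, $\Phi\sim_r\Phi^0$ means $\Theta_\Phi\sim_r\Theta_{\Phi^0}$, and similarly for $\approx_r$.
\end{definition}

Both relations are preserved by the following operation, which we call \emph{padding}. Choose an open subgroup of $\cO^\times$ on which $(1+a)/2$ is a unit in the kernel of $\omega$. Let $\xi$ be a linear combination of unitary characters of $F^\times$ which agrees on $\cO^\times$ with the indicator function of this subgroup. Padding replaces $\Theta$ and $\Theta^0$ by $\xi\rtimes\Theta$ and $\xi\rtimes\Theta^0$, and acts on virtual parameters accordingly. It preserves $\sim_r$ and $\approx_r$ by the formula for induced characters, since $t(a,g)=\frac12(1+a)t(g)$ on $\GL_1\times G(U)$. The coefficients of $\xi$ sum to $1$, so padding does not change $E$. By Corollary \ref{cor:standard} it does not change $\EP$ either.

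\subsection{Quasi-characters}

A \emph{quasi-character} is a class function which, near each semisimple element, is a linear combination of Fourier transforms of nilpotent orbital integrals on the centraliser \cite[\S4]{Wal10}. Characters are quasi-characters, by Harish-Chandra, and so are their products with locally constant class functions.

\begin{lemma}\label{lem:density}
Let $\vartheta$ be a stable, $c$-invariant quasi-character of $G=G(U^+)$, transforming under $Z$ by $\omega$. Then there is a virtual parameter $\Phi$ such that $\vartheta=\Theta_\Phi$ on compact elements. If $\vartheta$ vanishes on elliptic elements, $\Phi$ can be chosen to involve only non-discrete parameters.
\end{lemma}

\begin{proof}
We first show that any quasi-character of a Levi subgroup $M$, transforming by $\omega$, agrees with a virtual tempered character on compact elements. We argue by induction on $M$. By a partition of unity, we may assume that it is supported in a small invariant neighbourhood of $Zx$, for a compact semisimple element $x$. If $x$ is not elliptic, its connected centraliser lies in a proper Levi subgroup, and the quasi-character is induced from that subgroup. If $x$ is elliptic, it is the quasi-character attached to a strongly cuspidal function \cite[Corollary 5.7.2]{BP20}. Such a quasi-character is an integral of virtual tempered characters over finitely many families, each obtained by unramified twisting of an inducing datum \cite[Proposition 5.6.1]{BP20}. On compact elements the character is constant along each family, and the claim follows.

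Thus $\vartheta=\sum_M\Ind_M^G\Theta_M$ on compact elements, where $M$ runs over the classes of Levi subgroups, and $\Theta_M$ is elliptic and invariant under the normaliser of $M$. We make the terms stable, starting from the largest $M$. Subtract the terms already treated. On the compact elements that are elliptic in $M$, only $\Theta_M$ then contributes, so $\Theta_M$ is stable there. Without changing it on compact elements, we can write $\Theta_M=\sum\tau\otimes\Theta_\tau$, where the $\tau$ are discrete series of the general linear factors, pairwise inequivalent under unramified twists. These $\tau$ are linearly independent on compact elliptic elements. So each $\Theta_\tau$ is stable on elliptic elements, and hence stable \cite[Theorem 6.1]{Art96}. Now average over $c$ and apply Theorem \ref{thm:moeglin}. If $\vartheta$ vanishes on elliptic elements then $\Theta_G=0$, which gives the last assertion.
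\end{proof}

\subsection{Genuine characters in odd dimension}

\begin{proposition}\label{prop:vanish}
Suppose $\omega(-1)=-1$ and $\dim V$ is odd. For each $\Theta\in R_\omega(V)$ there is $r>0$ such that $\Theta(g)=0$ for all elliptic regular $g$ with $D(g)<r$.
\end{proposition}

\begin{proof}
There are finitely many classes of elliptic maximal tori, and each is compact modulo $Z$. So it suffices to take an element $x$ of such a torus with $t(x)=0$, and to show that $\Theta$ vanishes on the regular elements of the torus near $x$.

Let $V_+$ and $V_-$ be the eigenspaces of $\bar x$ for $1$ and $-1$. Then $\dim V_+$ is odd, and $\dim V_-$ is even and non-zero. We can write $x=x_-x'$, where $x_-$ is the product of an orthogonal basis of $V_-$ and $x'\in G((V_+\oplus V_-)^\perp)$. Let $h\in G(V)$ be the product of an anisotropic vector $v\in V_-$ and an orthogonal basis of $V_+$. Then $hxh^{-1}=-x$. On the Lie algebra $\mathfrak g_x$ of the centraliser, $h$ acts by the reflection in $v$ on the factor $\mathfrak{so}(V_-)$, and trivially on the other factors. Since $\omega(-1)=-1$, we have
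\[ \Theta\big(x\exp(hYh^{-1})\big)=-\Theta(x\exp Y) \]
for small $Y\in\mathfrak g_x$. Hence the local expansion of $\Theta$ at $x$ involves only nilpotent orbits whose component $\mathfrak o$ in $\mathfrak{so}(V_-)$ is not stable under $\mathrm O(V_-)$.

If the partition of $\mathfrak o$ has an odd part, the centraliser of a point of $\mathfrak o$ in $\mathrm O(V_-)$ has a rational element of determinant $-1$. So all the parts are even. The reductive centraliser is then a product of symplectic groups, so $\mathfrak o$ is the whole set of rational points of its geometric orbit. This orbit is even and non-zero, hence is the Richardson orbit of its Jacobson--Morozov parabolic subalgebra $\mathfrak p\neq\mathfrak{so}(V_-)$. The orbital integral of $\mathfrak o$ is therefore induced from the zero orbit of a Levi factor of $\mathfrak p$. Its Fourier transform is supported on the conjugates of $\mathfrak p$, which contain no elliptic regular element.
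\end{proof}

\begin{corollary}\label{cor:decomp}
Let $\Phi$ be a virtual parameter.
\begin{enumerate}[(a)]
\item For every $r$ there is a virtual parameter $\Phi^0$, with trivial similitude character, such that $\Phi\sim_r\Phi^0$.
\item In odd dimension, with $\omega(-1)=-1$, and for all small $r$, there is a combination $\Psi$ of non-discrete parameters such that $\Phi-\Psi\approx_r\Phi^0$ for some $\Phi^0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply Lemma \ref{lem:density} to $\omega(t)^{-1}\Theta_\Phi\mathbf 1_{D\geq r}$. For (b), apply it also to $\Theta_\Phi\mathbf 1_{D<r}$, which vanishes on elliptic elements by Proposition \ref{prop:vanish}.
\end{proof}

\section{Locality of periods and root numbers}\label{sect:local}

In this section we express $\EP$ and $E$ as integrals of characters over small neighbourhoods of the diagonal, against kernels that do not depend on $\omega$. We shall not need to evaluate these integrals.

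\subsection{Truncated resolutions}

Let $\Sigma$ be a convex subcomplex of a Bruhat--Tits building and $M$ a vector space. A family of idempotents $e_x$ of $M$, indexed by the vertices of $\Sigma$, is \emph{consistent} if $e_x$ and $e_y$ commute for adjacent $x,y$, and $e_xe_ze_y=e_xe_y$ whenever $z$ is adjacent to $x$ and lies in the hull of $x$ and $y$. For a facet $\ff$, let $e_\ff$ be the product of the $e_x$ over its vertices. We use the following extension of the resolution of Schneider--Stuhler \cite{SS97}.

\begin{theorem}[{Meyer--Solleveld \cite[Theorem 2.4]{MS10}}]\label{thm:MS}
For a consistent family, the cellular chain complex of $\Sigma$ with coefficients $e_\ff M$ is a resolution of $\sum_xe_xM$.
\end{theorem}

(To obtain a family indexed by all vertices of the building, put $e_x=0$ outside $\Sigma$.)

Let $\widetilde\Gamma$ be $G(W)$ or $(\GL_{2n}\times\GL_1)\rtimes\langle\theta\rangle$, and let $\Gamma=\widetilde\Gamma/Z$. Let $M$ and $\sigma$ be representations of $\widetilde\Gamma$ on which $Z$ acts by $\omega$ and $\omega^{-1}$, with $\sigma$ of finite length. Suppose that:
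\begin{enumerate}[(1)]
\item $\Gamma$ acts on $\Sigma$ with finitely many orbits of facets and compact open stabilisers $K_\ff$;
\item for all large $m$ we have an equivariant consistent family of finite-rank idempotents $e_{x,m}$, and for each $x$ the spaces $e_{x,m}M$ increase to $M$;
\item each Bernstein component of $M$, for the identity component of $\widetilde\Gamma$, is finitely generated.
\end{enumerate}

\begin{proposition}\label{prop:trunc}
The homology $H_*(\Gamma,M\otimes\sigma)$ is finite-dimensional. For all large $m$, its Euler characteristic is
\[ \sum_{\ff\in\Gamma\backslash\Sigma}(-1)^{\dim\ff}\int_{K_\ff}o_\ff(k)\,\tr(ke_{\ff,m}\mid M)\,\sigma(k)\,\mathrm dk. \]
Here $o_\ff$ is the orientation character, $\sigma(k)$ is the character of $\sigma$, and $K_\ff$ has volume $1$.
\end{proposition}

\begin{proof}
The subrepresentations $M_m=\sum_xe_{x,m}M$ exhaust $M$. Only the finitely many Bernstein components meeting $\sigma^\vee$ contribute to the homology, and by (3) $M_m$ and $M$ agree on these for large $m$. By Theorem \ref{thm:MS}, the homology of $M_m\otimes\sigma$ is computed by a finite complex whose terms are sums of the finite-dimensional spaces $(e_{\ff,m}M\otimes\sigma\otimes o_\ff)_{K_\ff}$. The integrals are their dimensions.
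\end{proof}

For (3) we use \cite[Theorem A]{AAG12}: if $H\subset G$ is a spherical subgroup with finite multiplicities, then $C_c^\infty(G/H)^K$ is finitely generated over the Hecke algebra of each compact open subgroup $K$. Apply this to the diagonal subgroups of $G(V)\times G(W)$, for a hyperplane $W\subset V$, and of $\GL_{2n+1}\times\GL_{2n}$. The multiplicities are finite by \cite{ET23} and \cite{AGRS10}. It follows that the restriction of a finite-length representation from the larger group to the smaller one has finitely generated Bernstein components.

\subsection{Euler--Poincar\'e characteristics}\label{ss:EP}

\begin{proposition}\label{prop:locEP}
Let $(V,W)$ be a relevant pair. The spaces $B_i(\pi,\sigma)$ are finite-dimensional. If $\Theta\in R_\omega(V)$ and $\Theta'\in R_{\omega^{-1}}(W)$ satisfy $\Theta\approx_r\Theta^0$ and $\Theta'\sim_r\Theta'^0$, then $\EP(\Theta,\Theta')=\EP(\Theta^0,\Theta'^0)$.
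\end{proposition}

\begin{proof}
By Proposition \ref{prop:mackey} and padding, we may assume that $V=W\perp Fv_0$. Let $q$ be the quadratic form. The points of the building of $\SO(V)$ are norms $\alpha$ on $V$ \cite{BT87}. On the apartment of a Witt decomposition with anisotropic kernel $V_{\mathrm{an}}$, they are given by
\[ \alpha\Big(\sum a_iv_i+w\Big)=\max\big(|a_i|\alpha(v_i),\,|q(w)|^{1/2}\big),\qquad \alpha(v_i)\alpha(v_{-i})=1\quad(i\neq0). \]
The walls of the short roots are where $\alpha(v_i)$ lies in $|q(V_{\mathrm{an}}\smallsetminus0)|^{1/2}$. For a large $C$ in this set, put $\Sigma=\{\alpha:\alpha(v_0)\leq C\}$. It meets each apartment in an intersection of half-apartments, so it is a convex subcomplex, and it is stable under $\Gamma=\SO(W)$. The $\Gamma$-orbits of facets of $\Sigma$ conjugate to a given facet correspond to the orbits of its stabiliser on a compact subset of the quadric $q(v)=q(v_0)$. These orbits are open, so (1) holds.

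Take $M=\pi$, and let $e_{\ff,m}$ be the average over the Schneider--Stuhler subgroup $K_{\ff,m}\subset G(V)$. These idempotents are consistent \cite[\S2.2]{MS10}, and the $K_{\ff,m}$ shrink to the identity. So Proposition \ref{prop:trunc} applies. It gives the first assertion, and, for large $m$,
\begin{equation}\label{eq:EPint}
\EP(\Theta,\Theta')=\sum_\ff(-1)^{\dim\ff}\int_{K_\ff}\int_{K_{\ff,m}}o_\ff(k)\,\Theta(ku)\,\Theta'(k)\,\mathrm du\,\mathrm dk.
\end{equation}
The same formula holds for $(\Theta^0,\Theta'^0)$. The integrals converge absolutely since characters are locally integrable, and the elements $k$ and $ku$ are compact.

Take $m$ so large that the following holds, uniformly for $k$ in the finitely many compact groups $K_\ff$. If $D(k)<r$, then $D(ku)<r$. If $D(k)\geq r$, then $D(ku)=D(k)$ and $\omega(t(ku))=\omega(t(k))$. In the first case both integrands vanish. In the second they are equal, because the factors $\omega(t(ku))$ and $\omega^{-1}(t(k))$ cancel.
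\end{proof}

\subsection{Root numbers}

Let $\phi$ and $\phi'$ be tempered parameters for $V$ and $W$, of the same dimension $2n>0$, and let $\delta$ be the discriminant character of $W$. Let $\cS$ be the Schwartz space of $F^{2n}$. The group $\Gamma=\GL_{2n}\rtimes\langle\theta\rangle$ acts on it by
\[ (gf)(v)=|\det g|^{1/2}f(vg),\qquad (\theta f)(v)=\hat f(vJ). \]
Hence $\Gamma$ acts on $\Omega=\Pi_\phi\otimes\cS\otimes\Pi_{\phi'}$, the characters $\omega^{\pm1}$ of $\GL_1$ cancelling.

\begin{lemma}\label{lem:RS}
The representation $\Pi_\phi\otimes\cS$ satisfies (3). The homology $H_*(\GL_{2n},\Omega)$ is a line in degree $0$, on which $\theta$ acts by $\delta(-1)^{a}E(\phi,\phi')$, for an integer $a$ depending only on $n$.
\end{lemma}

\begin{proof}
Let $\xi$ be a unitary character, and restrict the irreducible generic representation $\Pi_\phi\times\xi$ of $\GL_{2n+1}$ to $\GL_{2n}$. The sections supported on the big cell form a subrepresentation $\Pi_\phi\otimes\cS$. This gives (3), since Bernstein components are noetherian. The quotient is induced from a representation of $\GL_{2n-1}\times\GL_1$ on which $\GL_1$ acts by an unramified twist of $\xi$. For general $\xi$ it therefore has no homology against $\Pi_{\phi'}$. For generic representations of $\GL_{2n+1}\times\GL_{2n}$, the homology is a line in degree $0$, by \cite{JPSS83,AGRS10} and the vanishing theorem of Chan--Savin \cite{CS21}. So the same holds for $\Omega$.

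The dual line is spanned by the convergent Rankin--Selberg integral
\[ I(w,f,w')=\int_{N_{2n}\backslash\GL_{2n}}w(g)\,w'(dg)\,f\big((0,\dots,0,1)g\big)\,|\det g|^{1/2}\,\mathrm dg, \]
where $w,w'$ are $\psi$-Whittaker functions and $d=\operatorname{diag}(1,-1,\dots,1,-1)$. Our normalisation is
\[ (\theta w)(g)=\omega(\det g)\,w(J\,{}^tg^{-1}J^{-1}), \]
and similarly for $w'$ with $\omega^{-1}$. The central characters of $\Pi_\phi$ and $\Pi_{\phi'}$ take the values $\omega(-1)^n$ and $\omega(-1)^n\delta(-1)$ at $-1$.

Since $\det d=(-1)^n$ and $JdJ^{-1}=-d$, moving $\theta$ past $d$ produces a factor $\delta(-1)$. Write $J=w_0d_1$, with $w_0$ the antidiagonal permutation matrix and $d_1$ diagonal. The substitution $h=d_1g\,{}^tJ$ then turns $I(\theta w,\theta f,\theta w')$ into the dual integral of \cite[Theorem 2.7]{JPSS83}, except that $\hat f(v)$ may be replaced by $\hat f(-v)$. This costs at most another factor $\delta(-1)$. By the functional equation, the dual integral is
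\[ \big(\omega(-1)^n\delta(-1)\big)^{2n-1}\gamma(\tfrac12,\phi\otimes\phi',\psi)\,I(w,f,w'). \]
Finally $\gamma(\frac12)=\varepsilon(\frac12)$, because $\phi\otimes\phi'$ is tempered and self-dual, and $E(\phi,\phi')=\omega(-1)^n\delta(-1)^n\varepsilon(\frac12)$.
\end{proof}

\begin{proposition}\label{prop:locE}
Let $\Phi$ and $\Phi'$ be virtual parameters for $V$ and $W$, of any dimensions. If $\Phi\approx_r\Phi^0$ and $\Phi'\sim_r\Phi'^0$, then $E(\Phi,\Phi')=E(\Phi^0,\Phi'^0)$.
\end{proposition}

\begin{proof}
By padding, we may assume that both have dimension $2n>0$. Let $\Sigma$ be the building of the Levi subgroup $\GL_{2n}$ of $\mathrm{PGL}_{2n+1}$. It is a convex subcomplex of the building of $\mathrm{PGL}_{2n+1}$, whose vertices are the lattices $L\subset F^{2n}$. We let $\theta$ act by duality with respect to $J$. Then (1) holds.

Consider the Jacobi group, formed by the block upper-triangular matrices in $\GL_{2n+2}$ with diagonal blocks $(1,g,1)$. It acts on $M=\Pi_\phi\otimes\cS$, its Heisenberg radical acting on $\cS$ by the Schr\"odinger representation. Let $K_{L,m}$ be its intersection with $1+\varpi^m\operatorname{End}(\cO\oplus L\oplus\cO)$, and let $e_{L,m}$ be the average over $K_{L,m}$. These idempotents have finite rank, are $\Gamma$-equivariant, and exhaust $M$.

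They are also consistent. The groups attached to adjacent lattices normalise each other. Suppose that $L''$ lies in the hull of $L$ and $L'$, and choose a basis adapted to both. The valuation imposed on each matrix entry by $L''$ lies between those imposed by $L$ and $L'$. Order the basis of $F^{2n+2}$ according to the relative position of $L$ and $L'$. The Iwahori factorisation then gives $K_{L'',m}\subset K_{L,m}K_{L',m}$, and hence $e_{L,m}e_{L'',m}e_{L',m}=e_{L,m}e_{L',m}$.

The group generated by the $K_{L,m}$, for the vertices $L$ of a facet $\ff$, is the semidirect product of its intersections $K'_{\ff,m}$ with $\GL_{2n}$ and $K''_{\ff,m}$ with the Heisenberg group. The trace of $\theta$ on $H_*(\GL_{2n},\Omega)$ is the difference of the Euler characteristics for $\Gamma$ of $\Omega$ and of its twist by the sign character of $\langle\theta\rangle$. So Proposition \ref{prop:trunc} and Lemma \ref{lem:RS} give, for large $m$,
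\[ \delta(-1)^aE(\Phi,\Phi')=2\sum_\ff(-1)^{\dim\ff}\int_{K_\ff\cap\GL_{2n}\theta}\int_{K'_{\ff,m}}o_\ff(k)\tr\big(ku\mid\cS^{K''_{\ff,m}}\big)\,\widetilde\Theta_\Phi(ku)\,\widetilde\Theta_{\Phi'}(k)\,\mathrm du\,\mathrm dk. \]
The same formula holds for $(\Phi^0,\Phi'^0)$, with the same sign and the same kernel.

The value $\widetilde\Theta_\Phi(y)$ is a linear combination of the values of $\Theta_\Phi$ at the norms of $y$, with coefficients independent of $\omega$. The norms of $k$ and $ku$ are compact. By Lemma \ref{lem:t}, the twisted characters therefore satisfy the relations $\approx_r$ and $\sim_r$ at these elements. The integrands now agree for large $m$, exactly as for \eqref{eq:EPint}.
\end{proof}

\subsection{The comparison}

We assume from now on that $\omega(-1)=-1$.

\begin{theorem}\label{thm:EP}
Formula \eqref{eq:star} holds for $\omega$. Equivalently, for all tempered $\phi$ and $\phi'$,
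\[ \EP(X_{\phi,\eta},X_{\phi',\eta'})=\begin{cases}1&\text{if $(\eta,\eta')=(\chi,\chi')$,}\\0&\text{otherwise.}\end{cases} \]
\end{theorem}

\begin{proof}
We argue by induction on $\dim V$, for all $W$ at once. Suppose first that $\phi_1$ or $\phi_2$ is not discrete, so that it contains some $\tau\oplus\tau^*$. Removing this summand does not change the right side of \eqref{eq:star}. It does not change the left side either, by \eqref{eq:Tind} and Corollary \ref{cor:standard}. So the induction hypothesis applies. (If $\mu(V)=-1$ and nothing remains of $\phi_1\oplus\phi_2$, both sides are zero.)

Both sides of \eqref{eq:star} extend multilinearly to virtual parameters $\Phi_1,\Phi_2,\Phi_1',\Phi_2'$. By the previous case and Corollary \ref{cor:decomp}(b), we may assume that $\Phi_i\approx_r\Phi_i^0$ for $i=1,2$. Put $r'=r^2|2|^{\dim W}$, and choose $\Phi_j'^0$ with $\Phi_j'\sim_{r'}\Phi_j'^0$. The transfer factors are inflated, and norms of compact elements are compact. So Lemma \ref{lem:t} gives
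\[ T_V(\Phi_1,\Phi_2)\approx_{r^2}T_V(\Phi_1^0,\Phi_2^0),\qquad T_W(\Phi_1',\Phi_2')\sim_{r^2}T_W(\Phi_1'^0,\Phi_2'^0). \]
By Proposition \ref{prop:locEP}, the left side of \eqref{eq:star} is unchanged when the four virtual parameters are replaced by $\Phi_i^0$ and $\Phi_j'^0$. By Proposition \ref{prop:locE}, so is each $E(\Phi_i,\Phi_j')$. The formula thus follows from Theorem \ref{thm:classical}.

Summing over $\mu(V)=\pm1$ gives $\EP(T_{\phi,s},T_{\phi',s'})=\chi(s)\chi'(s')$, and Fourier inversion gives the second form of the statement.
\end{proof}

Let $\Wh$ denote the dimension of the space of Whittaker functionals, extended linearly to virtual representations of $G(U^+)$. Taking one of the two parameters to be zero, we obtain
\begin{equation}\label{eq:Wh}
\Wh(\Theta_\phi)=1.
\end{equation}

\section{$L$-packets}\label{sect:packets}

We now deduce the classification of the discrete series from Theorem \ref{thm:EP}. In this section $\phi$ may have either parity; $\phi'$ has the other one, and the arguments of $E$ are ordered accordingly.

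\subsection{Prescribing root numbers}

\begin{lemma}\label{lem:signs}
Let $\rho\otimes S_a$ and $\rho_1\otimes S_{a_1}$ be good, and let $b$ be odd with $1\leq b\leq a$. Then $\phi'=\rho^\vee\otimes(S_{a-b}\oplus S_{a+b})$ is a parameter of the opposite parity, and $E(\rho_1\otimes S_{a_1},\phi')=-1$ if and only if $\rho_1\cong\rho$ and $|a_1-a|<b$.
\end{lemma}

\begin{proof}
The representation $\kappa=\rho_1\otimes\rho^\vee$ is self-dual. Both factors have even dimension, so $\varepsilon(\kappa)^2=\det\kappa(-1)=1$, and the determinant factor in $E$ is trivial too. We have
\[ \varepsilon(\kappa\otimes S_k\otimes S_l)=\varepsilon(\kappa)^{kl}\det(-\mathrm{Frob}\mid\kappa^{I_F})^{kl-\min(k,l)}. \]
By self-duality, the determinant is $-1$ if $\kappa$ contains the trivial representation, that is, if $\rho_1\cong\rho$, and is $1$ otherwise. In the former case $a_1\equiv a\pmod2$. Then $\min(a_1,a-b)+\min(a_1,a+b)$ is odd exactly when $|a_1-a|<b$.
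\end{proof}

Taking $b=1$ and forming direct sums, we see that every character of $A_\phi$ equals $\chi$ for some tempered $\phi'$.

\subsection{Spread parameters}

We call a discrete parameter $\phi=\bigoplus_{i=1}^k\rho_i\otimes S_{a_i}$ \emph{$h$-spread} if $a_i\geq h$ and $|a_i-a_j|\geq h$ for all $i\neq j$. The next proof is a variant of M\oe glin's use of Jacquet modules in \cite[\S\S2.7--2.8]{Moe14}.

\begin{lemma}\label{lem:block}
If $\phi$ is $3$-spread, then $R_\phi$ has a basis consisting of classes of discrete series.
\end{lemma}

\begin{proof}
Put $x_i=(a_i-1)/2$. The representation $\tau=\rho_1\abs^{x_1}\times\dots\times\rho_k\abs^{x_k}$ is irreducible, so the operators $\Jac_{\rho_i,x_i}$ commute. Let $\cJ$ be their composite. A parameter of the same dimension as $\phi$ which contains every summand of $\phi$ is equal to $\phi$. So Proposition \ref{prop:endo} shows that $\cJ$ kills $R_{\phi_1}$ for $\phi_1\neq\phi$. It also shows that $\cJ$ is injective on $R_\phi$, and that each $\Jac_{\rho_i,x_i}$ kills $\cJ(R_\omega)$.

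Let $\pi$ be irreducible and tempered, with $\cJ\pi\neq0$. Since $\cJ$ kills all properly induced tempered representations, $\pi$ is a discrete series. There is an embedding $\pi\into\tau\rtimes\pi_0$ with $\pi_0$ an irreducible constituent of $\cJ\pi$. All the $\Jac_{\rho_i,x_i}\pi_0$ vanish and all the $x_i$ are positive, so the geometric lemma gives $\cJ(\tau\rtimes\pi_0)=\pi_0$. Hence $\cJ\pi=\pi_0$, and $\pi$ is the unique irreducible subrepresentation of $\tau\rtimes\pi_0$.

Thus $\cJ$ takes the classes $[\pi]$ that it does not kill to distinct irreducible classes. Their number is therefore the rank of $\cJ$, which is $\dim R_\phi$, and the other tempered classes span $\ker\cJ$. Each such $[\pi]$ is elliptic and orthogonal to $\ker\cJ$. By Proposition \ref{prop:endo}(a), it lies in $R_\phi$.
\end{proof}

\begin{proposition}\label{prop:spread}
If $\phi$ is $9$-spread, then each $X_{\phi,\eta}$ is the class of a discrete series.
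\end{proposition}

\begin{proof}
We may assume $\phi\neq0$. Let $\phi'$ be the sum of the $\rho_i^\vee\otimes(S_{a_i-3}\oplus S_{a_i+3})$ over those summands on which $\eta$ is non-trivial. Then $\phi'$ is $3$-spread, and $\chi=\eta$ by Lemma \ref{lem:signs}.

Each of $R_\phi$ and $R_{\phi'}$ has two orthonormal bases: the elements $X$, and the discrete series of Lemma \ref{lem:block}. In the first pair of bases, the matrix of $\EP$ has a single non-zero entry, equal to $1$, by Theorem \ref{thm:EP}. So its Hilbert--Schmidt norm is $1$. In the second pair of bases its entries are integers, so again just one entry is non-zero. Comparing the left kernels, we find that
\[ X_{\phi,\eta}=u_\eta[\pi_\eta] \]
for a discrete series $\pi_\eta$ and a complex number $u_\eta$ of absolute value $1$.

To determine $u_\eta$, let $d(\Theta)$ be the coefficient of the zero orbit in the local expansion of $\Theta$ at the identity, multiplied by $(-1)^l$, where $l$ is the split rank of $\SO(U)$. On a discrete series this is a positive multiple of the formal degree \cite{Rog81}. If $\phi_1$ and $\phi_2$ are both non-zero, then the values of $T_U(\phi_1,\phi_2)$ on the conjugacy classes in any elliptic regular stable class sum to zero, by the equivariance of transfer factors. Taking the homogeneous part of degree zero gives $d(T_U(\phi_1,\phi_2))=0$. Moreover $T_{U^+}(\phi,0)$ and $T_{U^-}(\phi,0)$ agree on corresponding classes up to the Kottwitz sign, so $d$ takes the same value on both.

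Hence $d(X_{\phi,\eta})$ is independent of $\eta$, and so all the $u_\eta$ equal a single number $u$. By \eqref{eq:Wh} we have $1=u\sum_{\eta(-1)=1}\Wh(\pi_\eta)$. So $u>0$, that is, $u=1$.
\end{proof}

\subsection{General tempered parameters}

\begin{proposition}\label{prop:effective}
For every tempered $\phi$, the elements $X_{\phi,\eta}$ are effective. Those with $\phi$ discrete are exactly the classes of discrete series, each occurring once.
\end{proposition}

\begin{proof}
By \eqref{eq:Tind} we may assume that $\phi=\bigoplus_{i=1}^k\rho_i\otimes S_{a_i}$ with all summands good and $a_1\leq\dots\leq a_k$. Choose integers $a_k<b_1<\dots<b_k$ with $b_i\equiv a_i\pmod2$, such that $\phi^\sharp=\bigoplus\rho_i\otimes S_{b_i}$ is $9$-spread. Lower $b_1$ to $a_1$ in steps of $2$, then $b_2$ to $a_2$, and so on. At each step the summand being lowered occurs only once, so Proposition \ref{prop:endo}(c) applies.

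All the signs that occur are $+$. Indeed, for any sub-sum of $\phi^\sharp$, the stable character is effective at the start, by Proposition \ref{prop:spread}. If it is effective before a step, then its Jacquet module $\pm\Theta_{\phi_1^-}$ is effective, and \eqref{eq:Wh} forces the sign to be $+$.

So the composite of these Jacquet functors takes $T_{\phi^\sharp,s}$ to $T_{\phi,\bar s}$, where $s\mapsto\bar s$ is the natural surjection $A_{\phi^\sharp}\to A_\phi$. It therefore takes $X_{\phi^\sharp,\eta^\sharp}$ to $X_{\phi,\eta}$, where $\eta^\sharp$ is the pullback of $\eta$. Hence $X_{\phi,\eta}$ is effective.

An effective elliptic element is a sum of discrete series. To see this, induce a discrete series from a proper Levi subgroup, and consider the linear form which sends each irreducible representation to its multiplicity in the result. It vanishes on elliptic elements, since the regular character of the $R$-group vanishes away from the identity \cite[\S2]{Art93}.

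For discrete $\phi$ the $X_{\phi,\eta}$ are elliptic and orthonormal, so they are distinct classes of discrete series. For non-discrete $\phi$, the sum $\sum_\eta X_{\phi,\eta}=T_{\phi,1}$ is properly induced, so no $X_{\phi,\eta}$ contains a discrete series. Since the $X_{\phi,\eta}$ span $R_\omega$, every discrete series is accounted for.
\end{proof}

Write a tempered parameter as $\phi=\tau\oplus\phi_d\oplus\tau^*$ with $\phi_d$ discrete, and let $P_\phi$ be the set of classes occurring in $T_{\phi,1}=\tau\rtimes T_{\phi_d,1}$. By Harish-Chandra's classification of tempered representations, the sets $P_\phi$ partition the tempered classes. We have $R_\phi\subset\operatorname{span}P_\phi$ by effectivity, and the $R_\phi$ span $R_\omega$. Hence
\begin{equation}\label{eq:span}
R_\phi=\operatorname{span}P_\phi.
\end{equation}

\begin{lemma}\label{lem:embed}
Let $\pi$ be a discrete series with parameter $\phi$, and suppose that $\Jac_{\rho,x}\pi\neq0$. Then $x>0$ and $\phi$ contains $\rho\otimes S_{2x+1}$. Up to $c$, there is an embedding $\pi\into\Delta_\rho[x,y]\rtimes\pi_1$ with $\pi_1$ a discrete series, where either $y=x$ and $\pi_1$ has parameter $\phi^-$, or $y=1-x$ and $\pi_1$ has parameter $\phi-\rho\otimes(S_{2x+1}\oplus S_{2x-1})$.
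\end{lemma}

\begin{proof}
The first claim follows from Casselman's criterion and Proposition \ref{prop:endo}(b). By Proposition \ref{prop:endo}(c) and \eqref{eq:span}, we have $\pi\into\rho\abs^x\rtimes\pi_0$ with $[\pi_0]\in P_{\phi^-}$. If $\phi^-$ is discrete we are done. Otherwise $\pi_0\into\Delta\rtimes\pi_1$, where $\Delta=\Delta_\rho[x-1,1-x]$ and $\pi_1$ is as in the second case. The representation $\rho\abs^x\times\Delta$ has two constituents. One is $\Delta_\rho[x,1-x]$, and the other embeds in $\Delta\times\rho\abs^x$. Since $\pi$ has no $\GL$-component of slope $0$, it embeds in the representation induced from the first.
\end{proof}

\section{Proofs of the main theorems}\label{sect:proofs}

It remains to pass from Euler--Poincar\'e characteristics to multiplicities, and from tempered to generic parameters.

\subsection{Vanishing of higher homology}

The periodicity argument below is adapted from \cite{Che23}.

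\begin{theorem}\label{thm:ext}
If $\pi$ and $\sigma$ are tempered, then $B_i(\pi,\sigma)=0$ for $i>0$.
\end{theorem}

\begin{proof}
We use induction on $\dim V+\dim W$, and may assume that $\pi$ and $\sigma$ are irreducible. If either is not a discrete series, it is a direct summand of a properly induced tempered representation, and Corollary \ref{cor:standard} applies. If both are supercuspidal, the result is clear: coinvariants for $N$ are exact, and the representation of the smaller group is projective.

Otherwise, choose $(\rho,x)$ with $x$ minimal such that $\Jac_{\rho,x}$ is non-zero on $\pi$ or on $\sigma$. By symmetry, suppose that it is non-zero on $\pi$. With the notation of Lemma \ref{lem:embed}, put
\[ I^+=\Delta_\rho[x,y]\rtimes\pi_1,\qquad I^-=\Delta_\rho[-y,-x]\rtimes\pi_1. \]
These have the same constituents. The Langlands quotient $L$ of $I^+$ occurs once, and is the unique irreducible subrepresentation of $I^-$.

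Both segments are transverse to $\sigma$. Indeed, all their exponents are at least $-x$, so otherwise $\sigma$ would have a $\GL$-component with all exponents at most $x-\frac12$. This contradicts the choice of $x$. By Proposition \ref{prop:mackey} and induction, $B_i(I^\pm,\sigma)=0$ for $i>0$.

We claim that $L$ is the only non-tempered constituent. A non-tempered constituent embeds in some $\tau\rtimes L'$, with $\tau$ a segment of negative slope. By the geometric lemma, $\tau$ is a constituent of
\[ \Delta_\rho[-y,-i]\times\Delta_\rho[x,j+1]\times\tau_1,\qquad y-1\leq i\leq j\leq x, \]
where $\tau_1$ is empty or a $\GL$-component of $\pi_1$. Every factor has slope at least $0$ unless $i=j=x$. So $i=j=x$, and the exponents of the first factor have sum $-x$. Thus $\tau=\Delta_\rho[u,v]$ with $v\leq-x$ and $u+v\leq-1$. The sum of the exponents of $\tau$ is then at most $v$, hence at most $-x$. Since the $\GL$-components of $\pi_1$ have positive slope, $\tau_1$ is empty. So $\tau\rtimes L'=I^-$, which proves the claim.

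We therefore have exact sequences
\[ 0\to K^+\to I^+\to L\to0,\qquad 0\to L\to I^-\to K^-\to0, \]
with $K^\pm$ tempered. Discrete series split off from tempered representations with fixed central character \cite[III.7.2]{Wal03}. Hence $K^\pm=K\oplus K_1^\pm$, where $K$ is a direct sum of discrete series containing $\pi$, and $K_1^\pm$ has no discrete series constituent. The higher homology of $K_1^\pm$ vanishes by the first paragraph. So for $i>0$ we have
\[ B_i(K,\sigma)\cong B_{i+1}(L,\sigma)\cong B_{i+2}(K,\sigma). \]
These spaces vanish for large $i$, and hence for all $i>0$.
\end{proof}

\subsection{Tempered parameters}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix a tempered parameter $\phi$. By Lemma \ref{lem:signs} and Theorem \ref{thm:EP}, for each $\eta$ there is an element $Y_\eta=X_{\phi',\chi'}$ such that $\EP(X_{\phi,\eta_1},Y_\eta)$ is $1$ for $\eta_1=\eta$ and $0$ otherwise. So the $X_{\phi,\eta}$ are linearly independent, and by \eqref{eq:span} they form a basis of $\operatorname{span}P_\phi$.

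The matrix expressing them in terms of $P_\phi$ has non-negative integer entries, by Proposition \ref{prop:effective}. Its inverse has entries $\EP([\pi],Y_\eta)$. These are non-negative integers too, by Theorem \ref{thm:ext} and the effectivity of $Y_\eta$. Such a matrix is a permutation matrix. Since the $P_\phi$ partition the tempered classes, the theorem follows.
\end{proof}

\subsection{Generic parameters}

Write an arbitrary parameter as
\[ \phi=\phi_0\oplus\bigoplus_j\big(\tau_j\abs^{x_j}\oplus\tau_j^*\abs^{-x_j}\big), \]
with $\phi_0$ and the $\tau_j$ tempered and $x_1>x_2>\dots>0$. Then $A_\phi=A_{\phi_0}$. Let $I_{\phi,\eta}=\tau_1\abs^{x_1}\times\tau_2\abs^{x_2}\times\dots\rtimes\pi_{\phi_0,\eta}$ be the standard module, and let $\pi_{\phi,\eta}$ be its Langlands quotient. For special orthogonal groups, the next result is proved in \cite[\S2]{MW12} by a different method.

\begin{proposition}\label{prop:irred}
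If $\phi$ is generic, then $I_{\phi,\eta}$ is irreducible.
\end{proposition}

\begin{proof}
Let $(\phi^{\mathrm{ss}},N_\phi)$ be the Weil--Deligne representation attached to $\phi$. By the construction of the packets and repeated use of Lemma \ref{lem:embed}, $\pi_{\phi,\eta}$ is, up to $c$, a constituent of some $\rho_1\times\dots\times\rho_m\rtimes\pi_{\phi_1,\eta_1}$ with all factors supercuspidal and
\[ \phi^{\mathrm{ss}}=\phi_1^{\mathrm{ss}}\oplus\bigoplus(\rho_i\oplus\rho_i^*). \]
This holds for every parameter, so $\phi^{\mathrm{ss}}$ depends only on the cuspidal support of $\pi_{\phi,\eta}$.

Write $\phi=\bigoplus\kappa_i\abs^{y_i}\otimes S_{a_i}$ with the $\kappa_i$ unitary, and put
\[ e(\phi)=\sum a_iy_i^2\dim\kappa_i,\qquad n(\phi)=\tfrac1{12}\sum(a_i^3-a_i)\dim\kappa_i. \]
Then $e(\phi)+n(\phi)$ is the sum of the squares of the exponents of $\phi^{\mathrm{ss}}$, counted with dimension.

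Suppose that $I_{\phi,\eta}$ has another constituent, with parameter $\phi_2$. Then $\phi_2^{\mathrm{ss}}\cong\phi^{\mathrm{ss}}$. The Langlands exponent of $\phi_2$ is strictly smaller than that of $\phi$ \cite[XI.2.13]{BW00}, so $e(\phi_2)<e(\phi)$ and hence $n(\phi_2)>n(\phi)$.

On the other hand, consider the vector space of monodromy operators compatible with $\phi^{\mathrm{ss}}$, under the action of the centraliser of $\phi^{\mathrm{ss}}$. The dimension of the conormal space to the orbit of $N_\phi$ is the order of the pole of the adjoint $L$-function at $s=1$. As $\phi$ is generic, this orbit is dense. So the Jordan type of $N_\phi$ dominates that of $N_{\phi_2}$. Since $a^3-a$ is convex, we get $n(\phi_2)\leq n(\phi)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The characters $\chi$ and $\chi'$ depend only on the tempered parts of the parameters. Both take the value $E(\phi,\phi')$ at $-1$, so the corresponding spaces form a relevant pair. By Corollary \ref{cor:standard},
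\[ B_i(I_{\phi,\eta},I_{\phi',\eta'})\cong B_i(\pi_{\phi_0,\eta},\pi_{\phi_0',\eta'}). \]
This vanishes for $i>0$ by Theorem \ref{thm:ext}. For $i=0$ it therefore has dimension $\EP(X_{\phi_0,\eta},X_{\phi_0',\eta'})$, by Theorem \ref{thmB}, and Theorem \ref{thm:EP} computes this number. For generic parameters the standard modules are irreducible, by Proposition \ref{prop:irred}.
\end{proof}

\subsection{The Euler system for $\GSp_4$}

\begin{proof}[Proof of Theorem \ref{thmC}]
Take $V$ and $W$ split, of dimensions $5$ and $4$, so that $G(V)=\GSp_4(F)$ and $G(W)$ is the group $H(F)$ of \cite{LZ24}. Let $\pi$ be irreducible and tempered, with central character $\chi_1\chi_2$, where the $\chi_i$ are unitary. The representation $\sigma$ of \emph{op.cit.} is the restriction to $H(F)$ of
\[ \Ind\big(\abs^{\frac12-s_1}\chi_1^{-1},\abs^{s_1-\frac12}\big)\boxtimes\Ind\big(\abs^{\frac12-s_2}\chi_2^{-1},\abs^{s_2-\frac12}\big),\qquad\operatorname{Re}s_i\leq0. \]
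This is a principal series with dominant exponent. Up to $c$, it has the form considered in Corollary \ref{cor:standard}, with $\sigma_0$ living on the zero space. Hence
\[ \dim\Hom_{H(F)}(\pi\otimes\sigma,\CC)=\Wh(\pi). \]
This is Corollary 2.3.5 of \emph{op.cit.} with no condition on the central character. That condition enters the proof of Theorem B of \emph{op.cit.} only through this corollary.
\end{proof}

\end{document}
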